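# Hidden Audits in Team Dynamics: Can Players Cooperate Without Talking?

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies repeated games with three or more players who observe only noisy, correlated, private signals and cannot communicate. We ask whether patient players can cooperate when each has only a few signals, however large the team. Our tool is an audit lottery whose odds are known and whose outcome is hidden. Suppose that all players have the same number of signals and that the signal distribution is generic. We obtain three results. First, if there are at least as many signals as any one player has actions, every interior feasible payoff above a common pure punishment is a sequential equilibrium payoff for patient players. Second, with twice as many signals, the same holds for every interior feasible payoff above the pure-action minmax. Third, in work-or-shirk teams of three or more, two signals per worker give the full folk theorem. No public signal, public randomization or mediator is used.

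**Keywords:** repeated games, private monitoring, folk theorem, teams, peer monitoring

**JEL Codes:** C72, C73, D82, L23

## 1 Introduction

Members of a team rarely see the same evidence about one another. Each forms an impression from the work that crosses his own desk, just as each firm in a cartel sees only its own sales (Stigler, 1964). A player who suspects shirking therefore cannot be sure that anyone shares his suspicion, and this makes punishment hard to organize.

For two players, Sugaya (2022) proves a generic folk theorem for this setting. For three or more players, the known theorems need communication, nearly perfect signals, conditionally independent signals, or a number of signals that grows with the team. To our knowledge, generic efficiency was open even in the three-player prisoners' dilemma with two signals each. We ask: Can a team cooperate in silence when its members' signals are coarse and correlated? How many signals does each member need?

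Our approach has a parallel in Cheng, Dogan and Yildirim (2025). Their principal has one AI agent and several positions to fill. She does best by announcing a lottery over positions and concealing the draw, so that each worker responds to the expected consequences of shirking. We apply a similar device to a different scarce resource, the time that players spend passing evidence through their actions. Reporting on every period would consume the gains from cooperation. Reporting on known periods would leave the rest unpoliced. A hidden lottery over positions polices all periods at a vanishing cost.

Three obstacles stand in the way. First, no principal is available to run the lottery. We arrange the positions in a cube and let each monitor draw one coordinate. Second, a player's own signals tell him how his audit is going, and good news invites him to shirk. We use the pooled signals of the other players to estimate his entire private history, so that the estimation error has mean zero given everything he knows. Third, he can jam the reports about him. We construct a reporting stage in which jamming never pays, whatever he has learned.

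These devices convert a statistical review procedure, which need not be an equilibrium, into an exact sequential equilibrium. The main result, Proposition 5, follows. Let $\bar A$ be the largest number of actions of any player. Then $\bar A$ signals each generically suffice for a folk theorem with a common pure punishment, such as a pure static equilibrium. With $2\bar A$ signals, the threat can be lowered to the pure-action minmax. Neither number depends on the size of the team. We do not reach the mixed-action minmax, for a reason given in Section 4.2.

Our work belongs to the literature extending Fudenberg and Maskin (1986) and Fudenberg, Levine and Maskin (1994) to private monitoring. One strand allows communication (Compte, 1998; Kandori and Matsushima, 1998; Obara, 2009; Sugaya, 2012b; Chan and Zhang, 2016). At a fixed discount factor, communication can be indispensable (Awaya and Krishna, 2019). A second strand does without it, under nearly perfect monitoring (Sekiguchi, 1997; Piccione, 2002; Ely and Välimäki, 2002; Hörner and Olszewski, 2006) or conditional independence (Matsushima, 2004; Yamamoto, 2012). Fong, Gossner, Hörner and Sannikov (2011) allow some correlation in the two-player prisoners' dilemma.

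The closest work is Sugaya (2012a), the multi-player companion of Sugaya (2022). It reaches the mixed-action minmax, but each player needs a number of signals of the order of the total number of actions in the team. Our theorem covers the coarse signals that this excludes. Neither result contains the other.

Several of our ingredients are borrowed. The block structure, in which each player controls his neighbor's continuation payoff, is from Hörner and Olszewski (2006). Statistical reviews go back to Radner (1985), and the linking of incentives across periods to Abreu, Milgrom and Pearce (1991). Assumption 1 is a rank condition in the manner of Crémer and McLean (1988). Sugaya also uses reports on randomly chosen periods. Our voting procedure adapts the graded broadcast of Feldman and Micali (1997).

Section 2 presents the model and Section 3 the results. Section 4 applies them to team production and discusses their limits. Section 5 concludes. All proofs are in the appendices.

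## 2 Model

The players are $I=\{1,\dots,n\}$, with $n\ge3$ and indices taken modulo $n$. Player $i$ has a finite action set $A_i$ with $|A_i|\ge2$ and a finite signal set $Y_i$. Write $A=\prod_iA_i$ and $\bar A=\max_i|A_i|$.

**Information and payoffs.** In each period the players choose a profile $a\in A$, and a signal profile $y$ is drawn from $q(\cdot\mid a)$. The marginal distribution of $y_j$ is $q_j(\cdot\mid a)$. Each player observes only his own action and signal. Player $i$ maximizes
$$(1-\delta)\,E\sum_{t\ge1}\delta^{t-1}g_i(a_t).$$
The feasible set is $V=\operatorname{conv}g(A)$.

**Threats.** For a pure profile $\hat a$, let
$$r_i(\hat a)=\max_{a_i}g_i(a_i,\hat a_{-i}).$$
If $\hat a$ is a static equilibrium, then $r(\hat a)=g(\hat a)$. The pure-action minmax is $\underline v_i=\min_{\hat a}r_i(\hat a)$.

**Monitoring.** We use three conditions.

**Assumption 1 (pooled identification).** For every $i$ and $a_{-i}$, the vectors $q(y_i,\cdot\mid a_i,a_{-i})\in\mathbb R^{Y_{-i}}$, indexed by $(a_i,y_i)\in A_i\times Y_i$, are linearly independent.

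**Assumption 2 (individual identification).** For every $j$, the distributions $q_j(\cdot\mid a)$, $a\in A$, are distinct. For every $i$ and $a_{-i}$, the distributions $q_{i-1}(\cdot\mid a_i,a_{-i})$, $a_i\in A_i$, are linearly independent.

**Assumption 3 (attribution).** For every $j$, the distributions $q_j(\cdot\mid a)$ of any $2\bar A$ distinct profiles are linearly independent.

### 2.1 Discussion of Model Setup

**Pooled identification.** Assumption 1 says that the other players' signals, taken together, are informative about both what a player did and what he saw. It implies $q_i(y_i\mid a)>0$ for all $i$, $y_i$ and $a$. It puts no lower bound on precision.

**Identification by one player.** Assumption 2 lets each player detect his successor's deviations statistically. Assumption 3 implies Assumption 2, and it also lets a player tell different deviators apart.

**No outside instruments.** The transfers used below are bookkeeping devices. In the repeated game they become changes in the probabilities of future actions.

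## 3 Analysis

A *plan* for a block of $T$ periods assigns an action to each sequence of the player's own past signals in that block. Each player has a private state $x_i\in\{G,B\}$. The state of player $i-1$ determines whether player $i$ is to do well or badly.

**Definition 1.** A *protocol* for $v\in\mathbb R^n$ consists of $\varepsilon>0$, a length $T$, and, for each player, two plans $\sigma_i^G,\sigma_i^B$ with different first actions. Write $v_i^G=v_i+\varepsilon$, $v_i^B=v_i-\varepsilon$ and $\sigma^x=(\sigma_j^{x_j})_j$. For all $x$ and $i$ we require:

1. If $x_{i-1}=G$, player $i$'s expected undiscounted total under $\sigma^x$ is at least $Tv_i^G+5$.
2. If $x_{i-1}=B$, no plan gives him an expected total above $Tv_i^B-5$ against $\sigma^x_{-i}$.
3. He has a guess $\hat x_i$, based on his state and signals, that equals $x$ with probability at least $3/4$ under $\sigma^x$.

A protocol need not be an equilibrium, even approximately. We first show how to enforce any protocol, and then construct protocols.

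**Incentives for a fixed protocol.** In state $G$, player $i-1$ already promises $i$ his best continuation payoff and can only fine him. In state $B$ he can only reward him. Accordingly, let $s_i=-1$ if $x_{i-1}=G$, and $s_i=1$ if $x_{i-1}=B$. Suppose for now that a transfer could depend on player $i$'s own block history $h\in H_i=(A_i\times Y_i)^T$.

**Proposition 1.** *Under Assumption 1, fix a protocol. There is $\gamma>0$ such that, for each $i$ and $x_{-i}$, some $\phi:H_i\to\mathbb R$ has the following properties.*

1. *$s_i\phi(h)\ge4$ for every $h$.*
2. *Against $\sigma^x_{-i}$, both $\sigma_i^G$ and $\sigma_i^B$ give $E[\sum_tg_i(a_t)+\phi(h)]=Tv_i^{x_{i-1}}$.*
3. *Every other plan gives at most $Tv_i^{x_{i-1}}-\gamma$.*

**The audit lottery.** The other players can estimate $\phi(h)$ without bias from their pooled signals. The estimate may have the wrong sign, so we average over many blocks.

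Fix a large integer $R$ and let $K=R^n$. The players play block $0$ and then $K$ further blocks, indexed by $k\in\{1,\dots,R\}^n$ in a fixed order. Each player keeps his state throughout and restarts his plan in every block.

To audit player $i$, each $j\ne i$ secretly draws independent uniform numbers $c_j^1,\dots,c_j^R\in\{1,\dots,R\}$. His *dossier on $i$* contains:

- his state and these draws;
- his signals in block $0$;
- his signals in every block $k$ with $(k_i,k_j)=(u,c_j^u)$ for some $u$.

A dossier covers only $1+K/R$ blocks. Yet for each $u$, the dossiers share exactly one block $k^u$ with $i$-th coordinate $u$, and it is uniformly distributed among such blocks.

Let $e(h)=1$ if $h$ starts with the first action of $\sigma_i^G$, and $e(h)=-1$ otherwise. Write $\mathbf h=(h^k)_k$ for player $i$'s history in all $K+1$ blocks.

**Proposition 2.** *Under Assumption 1, there are $\kappa,c,C>0$ with the following property. For all large $R$ and each $i$, some function $F_i$ of the dossiers on $i$ satisfies $0\le F_i\le CK$ and*
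$$\Big|E[s_i(F_i+K)\mid\mathbf h]-\sum_k\phi(h^k)-\kappa\sum_{k\ne0}\big(e(h^0)e(h^k)-1\big)\Big|\le CKe^{-cR}$$
*for every $x_{-i}$ and every $\mathbf h$, provided the other players follow their plans.*

The term in $\kappa$ discourages player $i$ from switching between his two plans. The bound holds at every history, including unlikely ones and those that follow deviations. Hence no run of signals tells him that the audit has stopped mattering.

**Reporting through actions.** The dossiers must reach player $i-1$ through a noisy channel that player $i$ can disturb.

**Proposition 3.** *Under Assumption 2, there are $\beta<1$ and $\bar\lambda$ with the following property. Suppose that, for each $i$, every $j\ne i$ holds an $M$-bit message about $i$, and that $F_i\in[0,\bar F]$ is a function of these messages. For each $m$ there is a reporting stage of at most $2n^2Mm$ periods, with prescribed behavior, scores $|\lambda_{i,t}|\le\bar\lambda$ and a variable $Z_i\ge0$. The scores and $Z_i$ depend only on player $i-1$'s information, and:*

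1. *For all messages and all $\delta$, the prescribed behavior maximizes $E[\sum_t\delta^{t-1}(g_i(a_t)+\lambda_{i,t})+s_iZ_i]$, even if player $i$ knows $s_i$ and the messages.*
2. *Under that behavior, and given the messages, $E\sum_t(g_i(a_t)+\lambda_{i,t})=0$ and*
$$0\le E[Z_i]-F_i\le\bar F\big((1+\beta^m)^{nM}-1\big).$$

Player $i-1$ never decodes the messages. Instead, $Z_i$ is a polynomial with nonnegative coefficients in positive functions of his signals. Any interference by player $i$ moves the expectation of a factor in the direction that hurts him.

Combining the three propositions gives an exact equilibrium.

**Proposition 4.** *Under Assumptions 1 and 2, if $v$ has a protocol, then $v$ is a sequential equilibrium payoff for every $\delta$ close enough to one.*

### 3.1 The Folk Theorem

We can now state the main result. Write $v\gg w$ if $v_i>w_i$ for all $i$.

**Proposition 5.** *Let $n\ge3$, let Assumption 1 hold, and let $v$ be in the interior of $V$. Suppose that either*

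1. *Assumption 2 holds and $v\gg r(\hat a)$ for some $\hat a\in A$; or*
2. *Assumption 3 holds and $v\gg\underline v$.*

*Then there is $\underline\delta<1$ such that $v$ is a sequential equilibrium payoff for every $\delta\in(\underline\delta,1)$.*

In the first case the protocol uses alarms that a deviator can set off but cannot silence. An alarm spreads from player to player, much as shirking does in the domino effect of Winter (2010) and Cheng, Dogan and Yildirim (2025). Nobody needs to learn who deviated. In the second case the players vote through their actions, agree on the deviator, and minmax him.

**Corollary 1.** *Fix $g$, and let every player have the same number of signals. If this number is at least $\bar A$, Assumptions 1 and 2 hold for an open set of distributions $q$ of full measure. If it is at least $2\bar A$, so does Assumption 3.*

## 4 Extensions

### 4.1 Team Production

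Let each worker choose $a_i\in\{0,1\}$. If $k$ workers exert effort, a project succeeds with probability $p_k$, which increases in $k$. Worker $i$ has stake $\theta_i>0$ and effort cost $c_0>0$, so
$$g_i(a)=\theta_i\,p_{a_1+\dots+a_n}-c_0a_i.$$
While the relationship lasts, he sees only a binary private signal. Suppose that $\theta_i(p_1-p_0)\le c_0$ for all $i$, so that universal shirking is a static equilibrium. Suppose also that some feasible payoff is strictly better than $g(0)$ for everyone.

**Corollary 2.** *For every $n\ge3$ and generic $q$, the set of sequential equilibrium payoffs converges to $\{v\in V:v\ge g(0)\}$ as $\delta\to1$.*

### 4.2 Additional Discussions

**Mixed punishments.** The error in Proposition 2 is small but not zero. Strict preferences survive it, whereas indifferences generally do not. We restore indifference exactly for the choice of state, but not for randomization inside blocks. This is why our threats are pure. When one pure profile holds every player to his mixed-action minmax, as in Section 4.1, nothing is lost.

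**Excluded signal structures.** Assumption 1 fails for public signals and for conditionally independent signals. It also fails if one player has too many signals relative to the others combined, and it cannot hold for both players when $n=2$.

**Patience.** The variable $Z_i$ is occasionally very large, so the required discount factor is very close to one. We make no claim about rates of convergence.

## 5 Conclusion

A lottery with known odds and a hidden outcome lets a small amount of evidence discipline a long stretch of play. Three or more players can run such a lottery themselves and deliver its findings through their actions. Table 1 summarizes what this achieves under generic monitoring.

**Table 1. Summary of results**

| Signals per player | Payoffs sustained without communication |
|---|---|
| At least $\bar A$ | Interior feasible payoffs above a common pure punishment |
| At least $2\bar A$ | Interior feasible payoffs above the pure-action minmax |
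| Two, in a work-or-shirk team | In the limit, all feasible and individually rational payoffs |

## Appendix A: Supporting Statements

Throughout the appendices, fix two distinct actions $a_i^\circ$ and $a_i'$ for each player.

### A.1 Estimating a Private History

Fix plans $\sigma_{-i}$. For $h=(a_t,y_t)_{t\le T}\in H_i$ and a sequence $z$ of the other players' signals, define
$$P_T(h,z)=\prod_{t=1}^Tq\big(y_t,z_t\mid a_t,\sigma_{-i}(z_1,\dots,z_{t-1})\big).$$
Under any strategy of player $i$ that can produce $h$, the conditional law of $z$ given $h$ is proportional to $P_T(h,\cdot)$.

**Lemma 1.** *Under Assumption 1, for every $f:H_i\to\mathbb R$ there is a function $\hat f(z)$ with $E[\hat f(z)\mid h]=f(h)$ for all $h$.*

*Proof.* It suffices to show that the rows $P_T(h,\cdot)$ are linearly independent, since the equations
$$\sum_zP_T(h,z)\hat f(z)=f(h)\sum_zP_T(h,z),\qquad h\in H_i,$$
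then have a solution. We use induction on $T$, the case $T=0$ being trivial.

Suppose that the combination of rows with coefficients $b(h,a,y)$ vanishes, where $h$ has length $T-1$. For each $z$ of length $T-1$,
$$\sum_{a,y}\Big[\sum_hb(h,a,y)P_{T-1}(h,z)\Big]\,q\big(y,\cdot\mid a,\sigma_{-i}(z)\big)=0.$$
By Assumption 1, every bracket is zero. This holds for all $z$, so the induction hypothesis gives $b=0$. ∎

### A.2 From Nash to Sequential Equilibrium

The next fact is standard (Sekiguchi, 1997; Kandori and Matsushima, 1998).

**Lemma 2.** *If $q_i(y_i\mid a)>0$ for all $i$, $y_i$ and $a$, every Nash equilibrium payoff is a sequential equilibrium payoff.*

*Proof.* Write the equilibrium in behavior strategies. Every history of player $i$ has positive probability if he takes the actions it records. His beliefs are therefore given by Bayes' rule, and they are the limits of the beliefs induced by any vanishing trembles.

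At histories that his own strategy can reach, his continuation is already optimal. At all other histories, replace it by a strategy that is optimal at every history, which exists by discounted dynamic programming. The other players give these histories probability zero, whatever they do themselves. Making this change for every player thus preserves payoffs and beliefs and gives sequential rationality. ∎

## Appendix B: Proofs of Results

### B.1 Proofs of Section 3

**Proof of Proposition 1.** Call $h$ *obedient* if its actions follow $\sigma_i^G$ or follow $\sigma_i^B$. The first action determines which. All signal sequences of player $i$ have positive probability. Hence every other plan produces a disobedient history with positive probability. There are finitely many plans, so this probability has a positive lower bound.

*Case 1: $x_{i-1}=G$.* Let $W(\xi)$ be the expected total payoff from $\sigma_i^\xi$. Set $\phi(h)=Tv_i^G-W(\xi)\le-5$ if $h$ follows $\sigma_i^\xi$, and $\phi(h)=-C_0$ if $h$ is disobedient. For large $C_0$, all three properties hold.

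*Case 2: $x_{i-1}=B$.* Let $U(h^t)$ be player $i$'s maximal expected remaining payoff in the block after the partial history $h^t$. Let $Q(h^t,a)$ be the same maximum given that his next action is $a$. Define
$$\phi(h)=\sum_{t=1}^T\big[U(h^{t-1})-Q(h^{t-1},a_{i,t})\big]+\mathbf 1\{h\text{ obedient}\}+Tv_i^B-U(\emptyset)-1.$$
The brackets are nonnegative and $U(\emptyset)\le Tv_i^B-5$, so $\phi\ge4$. Under any plan, the expected stage payoffs and brackets telescope to $U(\emptyset)$. The expected total is therefore $Tv_i^B-\Pr(h\text{ disobedient})$.

Take $\gamma$ to be the smallest gap over the finitely many pairs $(i,x_{-i})$. ∎

**Proof of Proposition 2.** For each $x_{-i}$, take $\hat\phi$ and $\hat e$ from Lemma 1. Let $b$ bound their absolute values over all $i$ and $x_{-i}$, and put $\kappa=1/(b^2+1)$. Let $z^k$ be the other players' signals in block $k$. The dossiers determine $x_{-i}$, and hence $s_i$. They also determine
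$$X=\hat\phi(z^0)+\frac KR\sum_{u=1}^R\Big[\hat\phi(z^{k^u})+\kappa\big(\hat e(z^0)\hat e(z^{k^u})-1\big)\Big].$$
Set $F_i=\max\{s_iX-K,0\}$. For $K\ge b$ we have $|X|\le(b+2)K$.

The other players restart their plans in every block, so the joint probability of $\mathbf h$ and $(z^k)_k$ is proportional to $\prod_kP_T(h^k,z^k)$. Given $\mathbf h$, the $z^k$ are therefore independent, each with the law used in Lemma 1. Each $k^u$ is uniform on a set of $K/R$ blocks, and these sets partition the blocks other than $0$. Thus
$$E[X\mid\mathbf h]=\sum_k\phi(h^k)+\kappa\sum_{k\ne0}\big(e(h^0)e(h^k)-1\big).$$

Given $\mathbf h$, the $R$ variables $s_i\hat\phi(z^{k^u})$ are independent, are bounded by $b$, and have means of at least $4$. By Hoeffding's inequality, their average is at least $3$ except with probability $e^{-R/(2b^2)}$. When it is at least $3$,
$$s_iX\ge-b+3K-K\ge K,$$
and so $s_i(F_i+K)=X$. In all cases the two sides differ by at most $(b+3)K$. Take $C=b+3$ and $c=1/(2b^2)$. ∎

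**Proof of Proposition 3.**

*Step 1: Behavior.* Player $i-1$ uses his own message about $i$ directly. Each bit of a message about $i$ held by $k\notin\{i,i-1\}$ gets two slots of $m$ periods, labeled $0$ and $1$. In these slots, everyone except $k$ plays his component of $a^\circ$. The sender $k$ is *on* in the slot whose label equals the bit, and *off* in the other. When off, he plays $a_k^\circ$. When on, he plays $a_k'$ with probability $\rho$ and $a_k^\circ$ otherwise, independently across periods. We choose $\rho>0$ below.

*Step 2: Scores.* By Assumption 2, there are functions $\lambda_i^0,\lambda_i^1$ of $y_{i-1}$ such that, against $a^\circ_{-i}$ and for every $a_i$,
$$g_i+E\lambda_i^0=0,\qquad g_i+E\lambda_i^1=-\mathbf 1\{a_i\ne a_i^\circ\}.$$
For small $\rho$, the action $a_i^\circ$ still maximizes $g_i+E\lambda_i^1$ when one other player $k$ is on. Call the maximum $\omega_{ik}$.

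Use the score $\lambda_i^0$ when $i$ is the sender, and $\lambda_i^1-\omega_{ik}/2$ when $k\ne i$ is the sender. Each bit has one on slot and one off slot. Hence $E\sum_t(g_i+\lambda_{i,t})=0$ for all messages.

*Step 3: The variable $Z_i$.* For each value of $s_i$, Assumption 2 gives a function $\zeta(y_{i-1})$ such that $a_i^\circ$ uniquely maximizes $s_iE\zeta$ against $a^\circ_{-i}$. Because the distributions $q_{i-1}(\cdot\mid a)$ are distinct, a small perturbation of $\zeta$ also ensures that
$$E[\zeta\mid a_k',a^\circ_{-k}]\ne E[\zeta\mid a^\circ]$$
for every sender $k$. Add a constant so that $\zeta>0$. Now fix $\rho$ small enough for Step 2, and small enough that $a_i^\circ$ maximizes $s_iE\zeta$ when any one sender is on.

For each sender, the on and off means of $\zeta$ differ. In his slots, divide $\zeta$ by the larger mean. The two means become $1$ and a number at most $\beta$, where $\beta<1$ can be chosen uniformly.

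Index the transmitted bits about $i$ by $l$. For $w\in\{0,1\}$, let $Z_l(w)$ be the product of the normalized $\zeta$ over the slot of bit $l$ that has mean $1$ when this bit equals $w$. Define
$$Z_i=\sum_{\mathbf w}F_i(\mathbf w)\prod_lZ_l(w_l),$$
where $\mathbf w$ ranges over all strings of transmitted bits. Player $i-1$'s own message is held fixed in $F_i$, and $F_i=0$ on strings that encode no message.

Under the prescribed behavior, the periods are independent given the messages. We have $EZ_l(w)=1$ if $w$ is the true bit, and $EZ_l(w)\le\beta^m$ otherwise. Summing over $\mathbf w$ gives the bound in part 2.

*Step 4: Optimality.* Let player $i$ know $s_i$, the messages, and everything that has happened so far. Argue by backward induction. The other players' behavior does not depend on signals from this stage.

Suppose that player $i$ will conform from the next period on. In a slot for a message about him, the conditional expectation of $Z_i$ has the form $b_0+b_1E[\zeta\mid a_i]$. Here $b_1\ge0$, and neither coefficient depends on his current action. So $a_i^\circ$ maximizes both $s_iEZ_i$ and his current payoff plus score.

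In any other slot, his action does not affect $Z_i$. By Step 2, he is then indifferent if he is the sender, and prefers $a_i^\circ$ otherwise. ∎

**Proof of Proposition 4.**

*Step 1: Cycles.* A *cycle* consists of the $K+1$ blocks followed by a reporting stage whose messages are the dossiers. Since $T$ is fixed and $n\ge3$, a dossier needs $M=O(R^{n-1})$ bits. Take $m=\lceil\sqrt R\rceil$. The reporting stage then has length $N'=O(R^{n-1/2})=o(K)$, and the cycle has length $N=(K+1)T+N'$.

Let $\hat x_{i-1}$ be player $i-1$'s guess from block $0$. Define the transfer
$$\tau_i=s_i(Z_i+K)+\sum_{t\text{ in reporting}}\delta^{t-1}\lambda_{i,t}+N'v_i^{x_{i-1}}+d_i(\hat x_{i-1}),$$
with $d_i$ chosen in Step 3. It depends only on player $i-1$'s information. Player $i$'s *cycle payoff* is $\sum_{t=1}^N\delta^{t-1}g_i(a_t)+\tau_i$.

We claim that, for every $x_{-i}$, conforming in either own state maximizes the expected cycle payoff, and that the maximum is
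$$\sum_{t=1}^N\delta^{t-1}v_i^{x_{i-1}}.\tag{1}$$
By Proposition 3, we may assume that player $i$ conforms in the reporting stage.

*Step 2: Approximation.* Fix $x_{-i}$. Let $\Gamma(h)$ be his expected undiscounted payoff in a block given $h$, and put
$$\Pi(\mathbf h)=\sum_k\big[\Gamma(h^k)+\phi(h^k)\big]+\kappa\sum_{k\ne0}\big(e(h^0)e(h^k)-1\big).$$
Let $J(\mathbf h)$ be his expected cycle payoff given $\mathbf h$, omitting $d_i$. At $\delta=1$, Propositions 2 and 3 give
$$\big|J(\mathbf h)-\Pi(\mathbf h)-N'v_i^{x_{i-1}}\big|\le CKe^{-cR}+CK\big((1+\beta^m)^{nM}-1\big).$$
The right side tends to zero as $R\to\infty$.

Put $\gamma'=\min\{\gamma,2\kappa\}$ and $\eta=\gamma'/11$. Fix $R$ so that the right side is at most $\eta/2$, and so that
$$N'\big(\bar\lambda+\max_i|v_i|+\varepsilon\big)+4\eta\le K.\tag{2}$$
For all $\delta$ close enough to one, and for all $i$, $x_{-i}$ and $\mathbf h$, we then have
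$$\big|J(\mathbf h)-\Pi(\mathbf h)-N'v_i^{x_{i-1}}\big|\le\eta.\tag{3}$$
For such $\delta$ we may also assume that (1) is within $\eta$ of $Nv_i^{x_{i-1}}$.

*Step 3: Exact values.* If everyone conforms in the state profile $x$, Proposition 1 gives $E\Pi=(K+1)Tv_i^{x_{i-1}}$. Let $\Delta_i(x)$ be (1) minus $EJ$. By Step 2, $|\Delta_i(x)|\le2\eta$.

The stochastic matrix $\mathsf G(x,x')=\Pr(\hat x_{i-1}=x'\mid x)$ has diagonal entries of at least $3/4$. It is within $1/2$ of the identity in the maximum row-sum norm, so its inverse has norm at most $2$. Set $d_i=\mathsf G^{-1}\Delta_i$. Then $|d_i|\le4\eta$, and conforming yields exactly (1) for every $x$. Moreover, (2) and $Z_i\ge0$ give $s_i\tau_i\ge0$.

*Step 4: Optimality.* A pure strategy selects a plan at the start of each block, as a function of the earlier history. If its plan for block $0$ is $\sigma_i^\xi$, compare it with conforming in state $\xi$. Otherwise compare it with conforming in state $G$.

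Condition on any history at the start of the first block in which the two strategies select different plans. This history has the same probability under both, and the earlier terms of $\Pi$ agree. In that block, the deviating strategy does one of two things:

- It uses neither protocol plan, and loses at least $\gamma$ in the expectation of $\Gamma+\phi$.
- It uses the other protocol plan, and loses $2\kappa$ in the consistency term.

By Proposition 1, no later block yields more than conforming does. The consistency terms are never positive, and they vanish under conformity. The conditional expectation of $\Pi$ therefore falls by at least $\gamma'$.

By (3) and $|d_i|\le4\eta$, the conditional expected cycle payoff falls by at least $\gamma'-10\eta>0$. On paths where the two strategies never differ, the payoffs agree. This proves the claim of Step 1.

*Step 5: The repeated game.* Initially, each player independently chooses $G$ or $B$ with equal probability. At the end of each cycle, player $i-1$ privately draws his next state $x'_{i-1}$ so that
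$$E\big[v_i^{x'_{i-1}}\big]=v_i^{x_{i-1}}+(1-\delta)\delta^{-N}\tau_i.$$
The transfers are bounded uniformly in $\delta$ and satisfy $s_i\tau_i\ge0$. For $\delta$ close to one, the right side thus lies in $[v_i^B,v_i^G]$, and the lottery exists.

Condition on all events before a cycle and on the current states. By (1), every strategy of player $i$ satisfies
$$E\Big[(1-\delta)\sum_{t=1}^N\delta^{t-1}g_i(a_t)+\delta^Nv_i^{x'_{i-1}}\Big]\le v_i^{x_{i-1}},$$
with equality if he conforms in either own state. Iterating over cycles shows that no strategy gives him more than $(v_i^G+v_i^B)/2=v_i$, and that the prescribed strategy gives exactly $v_i$. The profile is a Nash equilibrium, and Lemma 2 completes the proof. ∎

### B.2 Proofs of Section 3.1

**Proof of Proposition 5.** By Proposition 4, it suffices to construct a protocol.

*Step 1: Common setup.* Choose $\varepsilon>0$ so that $v+[-5\varepsilon,5\varepsilon]^n\subset V$, and so that $v_i-2\varepsilon$ exceeds the relevant threat, $r_i(\hat a)$ or $\underline v_i$, for every $i$. By rational approximation, there is an integer $D$ with the following property. For each $S\subseteq I$, some list of $D$ pure profiles has an average payoff $w(S)$ with
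$$w_i(S)\le v_i-4\varepsilon\quad(i\in S),\qquad w_i(S)\ge v_i+4\varepsilon\quad(i\notin S).$$
Let $S(x)=\{i:x_{i-1}=B\}$.

In the first period of the block, player $i$ plays $a_i^\circ$ in state $G$ and $a_i'$ in state $B$. The rest of the block contains $L$ *play stretches* of $\ell$ periods each, where $L$ and $\ell$ are multiples of $D$. It also contains *message stretches* of $\lceil\sqrt\ell\rceil$ periods, whose number does not depend on $\ell$.

The plans below use averages of bounded functions of signals over single stretches. Call a realization *typical* if each such average is within a fixed tolerance of the average of its conditional means given the profiles actually played. The tolerances are specified below. For fixed $L$, the Azuma–Hoeffding inequality shows that the probability of a typical realization tends to one as $\ell\to\infty$, uniformly over strategies.

We verify two statements for typical realizations:

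- **(a)** If everyone conforms, everyone learns $S(x)$, and the average payoff in play stretches is $w(S(x))$.
- **(b)** If $x_{i-1}=B$ and everyone except possibly $i$ conforms, player $i$'s average payoff in play stretches is at most $v_i-2\varepsilon+O(1/L)$.

Taking first $L$ and then $\ell$ large gives all the requirements of Definition 1.

*Step 2: Part 1.* Each player $j$ holds a set of flags $S_j\subseteq I\cup\{*\}$, which can only grow. Initially $S_j=\{j+1\}$ if $x_j=B$, and $S_j=\emptyset$ otherwise.

The distributions $q_j(\cdot\mid a)$ are distinct. Hence there is a function $\psi_j(y_j)$ whose mean has a unique maximizing profile $a^j$. Scale and shift it so that the mean is $1$ at $a^j$ and at most $0$ elsewhere. By Assumption 2, for each $i$ and $a_{-i}$ there is also a function $u_i(a_{-i},y_{i-1})$ whose mean under $(a_i,a_{-i})$ is $g_i(a_i,a_{-i})$ for every $a_i$. We use tolerance $1/3$ for $\psi_j$ and $\varepsilon$ for $u_i$.

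There are $L$ rounds, each with three parts.

- *Relay.* There is one message stretch for each sender $k$, listener $j\ne k$ and flag. Everyone plays $a^j$, except that $k$ plays a different action if he held the flag at the start of the round. Player $j$ adds the flag if the average of $\psi_j$ is below $1/2$.
- *Play.* If $*\in S_j$, player $j$ plays $\hat a_j$ throughout the play stretch. Otherwise he cycles through his part of the list for $S_j$.
- *Review.* If $*\notin S_{i-1}$, player $i-1$ averages $u_i$ over the play stretch, evaluating it at the profiles in his own list. He adds $*$ if the average exceeds $w_i(S_{i-1})+\varepsilon$.

If everyone conforms, all players hold $S(x)$ after the first relay and never add another flag. This proves (a).

For (b), note that a flag sent by one conforming player to another always arrives. The reason is that the profile differs from $a^j$ in every period of the stretch, whatever player $i$ does.

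Let $U_r$ be the union of the sets held by the players other than $i$ at the start of round $r$, and let $U_{L+1}$ be the union at the end of the block. These sets increase and contain $i$. So $U_{r+1}=U_r$ in all but at most $n$ rounds. In such a round, each conforming player's set after the relay contains $U_r$ and is contained in $U_{r+1}$. All of them therefore hold exactly $U_r$.

If $*\in U_r$, player $i$ earns at most $r_i(\hat a)<v_i-2\varepsilon$ per period. If $*\notin U_r$, player $i-1$ added no flag in his review. Player $i$'s average payoff is then at most $w_i(U_r)+2\varepsilon\le v_i-2\varepsilon$. This proves (b).

*Step 3: A test for part 2.* All norms in this step and the next are $\ell^1$ norms. A *line* is a set of profiles obtained from one profile by varying a single player's action. Any two lines together contain at most $2\bar A$ profiles. By Assumption 3, there is $\chi\in(0,1]$ such that
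$$\Big\|\sum_b(\mu(b)-\nu(b))\,q_j(\cdot\mid b)\Big\|\ge\chi\,\|\mu-\nu\|\tag{4}$$
for all $j$ and all distributions $\mu,\nu$ that are each supported on a line.

Choose $\alpha\in(0,\chi/3]$ with $4\alpha\max_{i,a}|g_i(a)|\le\varepsilon\chi$, and put $\theta=\alpha/(1+4/\chi)$. Typicality now means that, in each stretch, each player $j$'s empirical signal distribution is within $\theta$ of $\sum_b\mu(b)q_j(\cdot\mid b)$. Here $\mu$ is the empirical distribution of the profiles played.

For a reference profile $a$ and a suspect $k$, let $\mathsf d_j$ be the distance from the empirical signal distribution of $j\ne k$ to the set
$$\bigcup_{i\notin\{j,k\}}\operatorname{conv}\{q_j(\cdot\mid b_i,a_{-i}):b_i\in A_i\}.$$
Let $f$ be the fraction of periods in which $k$ does not play $a_k$. Suppose that the prescribed profile is constant over the stretch, that $j$ conforms, and that at most one player deviates. Then $\mu$ is supported on a line, and we have:

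1. $\mathsf d_j\ge\chi f-\theta$. This follows from (4), since $k$ plays $a_k$ at every profile in the displayed set.
2. If $a$ is prescribed and $k$ conforms, then $\mathsf d_j\le\theta$.
3. If all players other than $k$ play $a_{-k}$, then $\mathsf d_j\le2f+\theta$.

Player $k$ *sends a bit* in a message stretch by playing $a_k^\circ$ for $0$ and $a_k'$ for $1$, while the others play $a^\circ_{-k}$. Player $j$ reads $1$ if and only if $\mathsf d_j>\alpha$, with reference profile $a^\circ$. By facts 1 and 2, and because $\chi-\theta>\alpha$, a bit sent between conforming players is read correctly.

*Step 4: Agreement.* After a stretch with reference profile $a$, an *inquiry on $k$* proceeds as follows. Each $j\ne k$ in turn sends the vote $\mathbf 1\{\mathsf d_j>\alpha\}$. His verdict is $0$ if $\mathsf d_j\le\theta$. Otherwise it is the maximum of his own vote and the votes he has read. Player $k$'s own verdict records whether he departed from $a_k$.

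Suppose first that $k$ conforms. If he played $a_k$, fact 2 makes every conforming player's verdict $0$. If he was sending the bit $1$, fact 1 makes every conforming player's vote and verdict $1$.

Suppose next that $k$ is the deviator. Then all voters conform, and all their votes are read correctly. If some $\mathsf d_j\le\theta$, fact 1 gives $f\le2\theta/\chi$. Fact 3 then gives $\mathsf d_{j'}\le\alpha$ for every voter $j'$, so all votes are $0$. Consequently, if any vote is $1$, all verdicts are $1$. If no vote is $1$, all verdicts are $0$, and fact 1 gives $f\le2\alpha/\chi$.

Thus the conforming players always reach the same verdict, and it is correct whenever the suspect conforms.

*Step 5: Part 2.* Each player $k$ first sends the bit $\mathbf 1\{x_k=B\}$, and an inquiry on $k$ follows. Each player forms the set $S$ of those $k+1$ for which his verdict on $k$ is $1$.

In the $r$-th play stretch, the players play the $r$-th profile of the periodically repeated list for $S$. An inquiry on every player follows. The first player to receive a verdict of $1$ in these later inquiries is *convicted*, with ties broken by index. In all remaining play stretches, the players use a fixed profile that attains his pure-action minmax. In the remaining message stretches they play $a^\circ$. Each player applies these rules using his own verdicts.

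By Step 4 and induction over stretches, the conforming players agree on $S$ and on any conviction, and they never convict a conforming player. This proves (a).

In case (b), we have $i\in S$, and only $i$ can be convicted. In each play stretch before the one that convicts him, he deviates in a fraction of at most $2\alpha/\chi$ of the periods. By the choice of $\alpha$, this gains him at most $\varepsilon$ per period. Each complete pass through the list therefore gives him at most $v_i-3\varepsilon$ on average. After conviction he earns at most $\underline v_i<v_i-2\varepsilon$. At most $D$ play stretches fall under neither bound, which proves (b). ∎

**Proof of Corollary 1.** Let $|Y|$ be the common number of signals. Each assumption is a finite list of requirements, and each requirement holds wherever some polynomial in $q$ is nonzero. It suffices to satisfy each requirement at one point of the product of simplices, since the polynomial then vanishes only on a closed null set.

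For Assumption 1, fix $i$ and $a_{-i}$. Since $|Y|^{n-1}\ge|A_i||Y|$, we can take the vectors in question to be distinct unit vectors multiplied by $1/|Y|$. For a requirement in Assumption 2 or 3, take the marginals in question to be distinct point masses. This needs at most $\bar A$ or $2\bar A$ signals, respectively. ∎

### B.3 Proof of Section 4.1

**Proof of Corollary 2.** Shirking guarantees worker $i$ at least $g_i(0)$, so every equilibrium payoff lies in the stated set. Also, $r(0)=g(0)$.

We next check that $V$ has nonempty interior. The payoff changes from $g(0)$ caused by a single worker's effort are the columns of the matrix
$$(p_1-p_0)\,\theta\mathbf 1^{\top}-c_0\,\mathrm{Id},$$
where $\theta=(\theta_i)_i$. This matrix is invertible unless $(p_1-p_0)\sum_i\theta_i=c_0$. In that case its columns span the hyperplane of vectors whose coordinates sum to zero, and a feasible $v\gg g(0)$ supplies the missing direction.

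The interior points of $V$ that strictly dominate $g(0)$ are therefore dense in the stated set. Apply Corollary 1 and part 1 of Proposition 5 to an arbitrarily fine finite net of such points. ∎
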